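\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\sq}{\mathord{/\!\!/}}
\def\R{\mathbb{R}}\def\C{\mathbb{C}}\def\Z{\mathbb{Z}}\def\E{\mathbb{E}}
\def\cH{\mathcal{H}}\def\cB{\mathcal{B}}\def\cA{\mathcal{A}}\def\cC{\mathcal{C}}\def\cD{\mathcal{D}}
\def\bD{\mathbf{D}}
\def\Par{{\rm Par}}\def\ind{{\rm ind}}\def\EFT{{\rm EFT}}\def\K{{\rm K}}
\def\re{\operatorname{Re}}

\begin{document}

\title[Field theories and super parallel transport]{Every $1|1$-dimensional Euclidean field theory is concordant to super parallel transport}
\author{Claude}
\date{Autonomous unpublished manuscript}

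\begin{abstract}
We prove the K-theory conjecture of Stolz and Teichner for smooth trace class representations of collared super paths, with any compact gauge group. The theories are not assumed to have a generator, to be bounded at short times, or to depend on the path to finite order.
\end{abstract}

\maketitle

\section{Introduction}

Let a compact Lie group $G$ act on a closed manifold $M$, and let $V$ be a $\Z/2$-graded equivariant vector bundle with invariant connection. Parallel transport along super paths in $M\sq G$ turns $V$ into a gauged Euclidean field theory of dimension $1|1$ \cite{Du,BEH}. Berwick-Evans and Han \cite{BEH}, extending \cite{Han}, showed that the trace of this transport around constant super loops is the equivariant Chern character. On concordance classes one obtains a map
\begin{equation}\label{eq:map}
\K_G(M)\longrightarrow \EFT_G[M].
\end{equation}
Stolz and Teichner conjectured that it is an isomorphism when $G$ is trivial, and proposed gauged theories as a source of equivariant cocycles \cite[\S1.5, \S1.7]{ST11}. This is the one-dimensional model for their conjecture on topological modular forms; see \cite{BE24}.

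The hard direction is surjectivity. If the propagators of a theory solve a Schr\"odinger equation on a fixed bundle, one can try to remove the zero modes by a finite rank perturbation and then send all energies to infinity. But the axioms provide no such equation. They allow the space of states at an instant to depend on the whole germ of the path, and they do not supply even one nonzero state that varies smoothly with this germ. There is then no finite rank perturbation to make. The goal of this paper is to prove surjectivity from the axioms alone.

\begin{thm}\label{thm1}
Every $G$-gauged $1|1$-dimensional Euclidean field theory over $M$, in the sense of \S\ref{sec:def}, is concordant to the super parallel transport of a $\Z/2$-graded equivariant vector bundle. The map \eqref{eq:map} is an isomorphism of rings.
\end{thm}

The axioms are smoothness, locality, gluing, equivariance and the trace class condition. We assume no generator, no estimate as the length tends to zero, no bound on the number of derivatives of the path that enter, and no self-adjointness. The concordances satisfy the same axioms, and in particular are local and trace class at every scale.

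The proof uses a local operator that every theory does have: the supercharge $Q$, obtained by varying the geometry of the world line. Its perturbation series need not converge, so we couple $Q$ to an auxiliary system with a \emph{dead time}. This keeps insertions apart and makes the series finite. We design the auxiliary system to slow down the low energy states exactly, while all other states still decay. An adiabatic limit then leaves finite rank data, which we match with the same limit of a vector bundle.

Spaces of field theories over a point were shown to represent K-theory in \cite{ST04,HST,Ch,Ul}, where energies are also allowed to escape to infinity. Over a manifold, Berwick-Evans constructs an index for infinitesimally generated theories that admit energy cutoffs \cite{BE23}. For finite $G$ he identifies finite rank effective theories on constant super paths with differential K-theory \cite{BE15}. Our index is Atiyah's index bundle \cite{At}. The limit in \S\ref{sec:adiabatic} is a relative of the adiabatic theorems of \cite{Ka,NR,Jo}, proved here by invariant splittings \cite{HP} because no generator is available. Placing eigenvalues by delayed feedback is an idea from control theory \cite{Sm,MO}.

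We treat complex, oriented theories of degree zero and do not impose reflection positivity. We formulate the axioms with collars of positive width. We do not prove an equivalence with the formalism of internal categories and sheaves of locally convex spaces in \cite{ST11}; see Remark~\ref{rmk:ST}.

\section{Field theories over a quotient stack}\label{sec:def}

\subsection{Collared super paths}

As in \cite{BEH}, the group $\E^{1|1}$ has product $(t,\theta)(t',\theta')=(t+t'+\theta\theta',\theta+\theta')$, and $D=\partial_\theta+\theta\partial_t$ generates left translations. A real number $r$ also denotes the central element $(r,0)$. A smooth map from a supermanifold $S$ to a graded Banach space is an even element of its completed tensor product with $C^\infty(S)$. Inequalities, supports and neighborhoods refer to reduced manifolds. Estimates on derivatives refer to even and odd partial derivatives, evaluated on the reduced manifold.

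Let $Y$ be a $G$-manifold. For a family of super paths $\gamma\colon S\times\R^{1|1}\to Y$ and $\zeta\in\E^{1|1}(S)$, put $\gamma_\zeta(\xi)=\gamma(\xi\zeta)$. A \emph{collar} is a pair $c=(\gamma,r)$ with a constant \emph{width} $r\in(0,1]$. A \emph{bordism} from $c_0=(\gamma_0,r_0)$ to $c_1=(\gamma_1,r_1)$ is a pair $(\gamma,\zeta)$, where $\zeta=(t,\theta)$ has \emph{length} $t>r_0+r_1$, and
\[
\gamma=\gamma_0\ \text{ near }[-r_0,r_0],\qquad \gamma_\zeta=\gamma_1\ \text{ near }[-r_1,r_1].
\]

\begin{defn}\label{def:eft}
A \emph{theory over $Y$} consists of a separable $\Z/2$-graded unitary representation $\cH$ of $G$ and, for each $S$-family of bordisms, a smooth map $E(c_1;\gamma,\zeta;c_0)$ from $S$ to the trace class operators $L^1(\cH)$. These \emph{propagators} are natural in $S$ and satisfy the following.
\begin{enumerate}
\item[(E1)] They depend on $\gamma$ only through its germ along $[0,t]$.
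\item[(E2)] $E(c_2;\gamma_\zeta,\eta;c_1)\,E(c_1;\gamma,\zeta;c_0)=E(c_2;\gamma,\eta\zeta;c_0)$.
\item[(E3)] $gE(c_1;\gamma,\zeta;c_0)=E(gc_1;g\gamma,\zeta;gc_0)g$ for $g\in G$, and the left side is smooth on $G\times S$.
\end{enumerate}
An \emph{isomorphism} between theories $E_{00}$ and $E_{11}$ consists of propagators $E_{10}$ and $E_{01}$ between their Hilbert spaces, satisfying (E1) and (E3), such that $E_{ij}E_{jk}=E_{ik}$ in the sense of (E2). \emph{Concordance} is the equivalence relation generated by isomorphism and by declaring the restrictions to $Y\times\{0\}$ and $Y\times\{1\}$ of a theory over $Y\times\R$ to be equivalent.
\end{defn}

Theories have pullbacks, direct sums and tensor products. A theory whose propagators vanish is isomorphic to zero.

\begin{rmk}\label{rmk:ST}
The trace class condition is what allows intervals to be bent and closed up into circles. Theories with a Hilbert space of states at each point, as in \cite{ST04,HST}, are included by ignoring the collars. In general our Hilbert space belongs to a collar. The states at an instant form a colimit over shrinking collars. As in \cite{ST11}, this space may depend on the germ of the path, and we do not require it to be a Hilbert space or to be locally trivial.
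\end{rmk}

\begin{ex}
Let $U\to Y$ be a graded equivariant bundle with invariant connection $\nabla$ and invariant odd endomorphism $q$, embedded as a summand of a trivial bundle. Solving $(\nabla_D+q)\psi=0$ along super paths \cite{Du} and extending by zero gives a theory $\Par(U,q,\nabla)$. By linear interpolation, its concordance class depends only on $U$.
\end{ex}

\begin{lem}\label{lem:local}
{\rm(a)} Propagators given only for widths $\le\rho$ and lengths $\le20\rho$, satisfying the axioms there, extend to a theory in which width $r$ is read as $\min(r,\rho)$. If they come from a theory, the extension is isomorphic to it.

{\rm(b)} Isomorphisms over the members of an invariant open cover of $Y$ that agree on intersections glue to an isomorphism over $Y$.
\end{lem}

\begin{proof}
For (a), cut a bordism, locally in $S$, into short pieces along thin collars, and compose. By (E2) a cut can be inserted, removed or moved without changing the result. Using the original width at one end defines the isomorphism. For (b), cut out a short piece that lies in one member of the cover, using thin collars whose paths stay in that member. Apply $E_{10}$ to this piece, $E_{00}$ before it and $E_{11}$ after it. By (E2) and the agreement on intersections, the result is locally constant in the position of the piece, hence independent of it.
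\end{proof}

\subsection{Gauge fields}

An equivariant super path in the sense of \cite{BEH} is a principal $G$-bundle $P\to S\times\R^{1|1}$ with a connection and an equivariant map to $M$. Let $D_A$ be the horizontal lift of $D$. Then $D_A^2$ differs from the horizontal lift of $\partial_t$ by a vertical field, given by an equivariant map $P\to\mathfrak g$, and the connection is equivalent to this map together with $D_A$. A point of $P$ over $0$ and the flow of $D_A$ trivialize $P$. This turns the data into a super path in $M\times\mathfrak g$, and changing the point acts by $G(S)$.

We therefore define a \emph{$G$-gauged theory over $M$} to be a theory over the $G$-manifold $M\times\mathfrak g$, and write $\EFT_G[M]$ for the concordance classes. The equivariant super parallel transport of \cite{BEH} is the pullback of $\Par(V,0,\nabla)$. Scaling $\mathfrak g$ shows that pullback from $M$ to $M\times\mathfrak g$ is a bijection on concordance classes. So it suffices to classify theories over the closed $G$-manifold $M$.

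\subsection{The spectrum and the index}

For $y\in Y$, write $E_{r'r}(y,\zeta)$ for the propagator of the constant path between constant collars of widths $r$ and $r'$. Put $e_t=E_{11}(y,t)$. Let $\cB_y\subset\cH$ be the algebraic sum of the generalized eigenspaces of the compact operator $e_3$ with nonzero eigenvalue. On each of them $E_{11}(y,-)$ extends to a representation of $\E^{1|1}$, so
\[
E_{11}(y,\zeta)=e^{-tH}(1-\theta Q),\qquad H=Q^2,\qquad (D+Q)E_{11}=0\quad\text{on }\cB_y,
\]
for an odd operator $Q$, the \emph{supercharge}. The eigenvalues $\lambda$ of $H$ are called the \emph{eigenvalues of $E$ at $y$}. Each left half plane contains finitely many. Since $|\lambda|^me^{-3\re\lambda}\le\|\partial_t^me_3\|$ for all $m$, we have, locally uniformly in $y$,
\begin{equation}\label{eq:growth}
(1+|\lambda|)^m\le C_m\,e^{\re\lambda}.
\end{equation}
Let $\cB_y^{\le c}$ be the part of $\cB_y$ with $\re\lambda\le c$. Let $O^c\subset Y$ be the open set where no eigenvalue has real part $c$. Over $O^c$ these spaces form a smooth finite rank $G$-bundle, the \emph{band} $B^c$, with smooth Riesz projection $P^c$. For a spectral subbundle with Riesz projection $P$, the maps
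\[
\iota_r=E_{r1}(y,3)e^{3H},\qquad \pi_r=e^{3H}PE_{1r}(y,3)
\]
satisfy $\pi_r\iota_r=1$. We use them to identify spectral subspaces for different widths. An isomorphism of theories identifies spectral subspaces in the same way.

Let $E$ be a theory over $M$. Choose a finite-dimensional representation $N$ and a smooth equivariant family $b\colon N\to\cB_x^{\rm odd}$, locally with values in a band, such that $Q\cB_x^{\rm ev}+b(N)=\cB_x^{\rm odd}$. Such a family is constructed in the next proof. Since $Q$ is invertible away from $\lambda=0$,
\[
U^+=\{(v,n)\in\cB^{\rm ev}\oplus N: Qv=bn\}
\]
is a $G$-bundle. Put $\ind\,E=[U^+]-[N]\in\K_G(M)$. Two choices $b,b'$ are compared by the families $(b,ub')$ and $(ub,b')$ for $u\in[0,1]$, so the index is well defined. The same construction over $M\times[0,1]$ shows that it is a concordance invariant. In finite rank it gives $\ind\,\Par(U,q,\nabla)=[U]$.

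\begin{lem}\label{lem:model}
For each $c>0$ there is a graded $G$-bundle $U\to M$ with an invariant odd endomorphism $Q_U$ that has the same spaces $\cB^{\le c}_x$ as $E$. The identifications are equivariant, intertwine the supercharges, and are smooth on the bands $B^{c'}$ for $c'\le c$.
\end{lem}

\begin{proof}
Choose finitely many $c_j>c$ and invariant functions $\kappa_j$ supported in $O^{c_j}$ with $\sum\kappa_j^2=1$. Near the support of $\kappa_j$, embed the odd part of $B^{c_j}$ in a trivial bundle with fiber a representation $N_j$, by a map $a_j$ with left inverse $b_j$ \cite{Se}. Put
\[
N=\bigoplus N_j,\qquad a=(\kappa_ja_jP^{c_j})_j,\qquad b=\sum\kappa_jb_j .
\]
Then $ba=\varrho(H)$, where $\varrho$ is locally constant near the spectrum, takes values in $[0,1]$, and equals $1$ on eigenvalues with $\re\lambda\le c$. Let $U=U^+\oplus\Pi N$. Fix $m>c$, and put
\[
H_N=m+a(H-m)b,\qquad \mu(\lambda)=m+\varrho(\lambda)(\lambda-m).
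\]
Thus $bH_N=\mu(H)b$ and $H_Na=a\mu(H)$. Since $\mu(\lambda)/\lambda=1$ near $0$, we may define
\[
Q_U(v,n)=n,\qquad Q_Un=\big(Q\,(\mu/\lambda)(H)\,bn,\ H_Nn\big).
\]
Embed $\cB^{\le c}$ in $U$ by $v\mapsto av$ for odd $v$ and $v\mapsto(v,aQv)$ for even $v$. This intertwines $Q$ and $Q_U$. An invariant complement is given by the vectors for which $bn$, respectively $v$, has no component in $\cB^{\le c}$. On it $Q_U$ maps the even part isomorphically to the odd part. The eigenvalues of $H_N$ there are $m$ or $\mu(\lambda)$ with $\re\lambda>c$, and these have real part greater than $c$.
\end{proof}

\section{Time changes and adiabatic limits}\label{sec:adiabatic}

\subsection{Changing the geometry of the world line}

Let $\sigma$ be a bounded even function on $S\times\R^{1|1}$. The odd vector field $\sigma D$ generates an action $\varphi$ of $\E^{1|1}$, and we put $\gamma^\sigma(\xi)=\gamma(\varphi_\xi(0))$. If $\sigma>0$ on $[0,t]$, there is a unique $\eta=(\tau,\vartheta)$ with $\varphi_\eta(0)=\zeta$. As functions of $\zeta$,
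\begin{equation}\label{eq:eta}
D\vartheta=1/\sigma,\qquad D\tau=\vartheta/\sigma,
\end{equation}
so the reduced value of the \emph{rescaled length} $\tau$ is $\int_0^t\sigma^{-2}$.

Now let $\sigma\colon Y\to(0,1]$ be invariant, and apply this to its pullback along each path. With $(\gamma,r)^\sigma=(\gamma^\sigma,r)$, the formula
\begin{equation}\label{eq:R}
R_\sigma E(c_1;\gamma,\zeta;c_0)=E(c_1^\sigma;\gamma^\sigma,\eta;c_0^\sigma)
\end{equation}
defines a theory. It is concordant to $E$, by interpolating between $\sigma$ and $1$. Its supercharge is $Q/\sigma$, and $R_\sigma\Par(U,q,\nabla)=\Par(U,q/\sigma,\nabla)$.

\subsection{The limit at a zero of the time change}

\begin{prop}\label{prop:adiabatic}
Let $E$ be a theory over $Y\times\R$, let $f\colon Y\to[0,1]$ be smooth and invariant, and put $\sigma(x,y)=1-f(x)(1-\tanh y)$. Suppose that along $W=\{\sigma=0\}$ the generalized eigenspace $B$ for $\lambda=0$ has locally constant rank, $Q$ vanishes on $B$, and all other eigenvalues have positive real part. Extend $B$ to a spectral subbundle near $W$ and write $Q|_B=\sigma q$.
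\begin{enumerate}
\item[(a)] The theory $R_\sigma E$ over $Y\times(0,\infty)$ extends uniquely to families of bordisms in $Y\times[0,\infty)$. Its restriction $E_0$ to $y=0$ is concordant to $E|_{y=1}$.
\item[(b)] Where $f=1$, the theory $E_0$ has $\cB=B$ with supercharge $q$. Over the interior of $\{f=1\}$ its propagators are $\iota_{r_1}\Par(B,q,\nabla)\pi_{r_0}$ for an invariant connection $\nabla$ on $B$.
\item[(c)] If $E=\Par(U,Q_U,\nabla^U)$, then $\nabla=P\nabla^UP$, where $P$ is the Riesz projection onto $B$.
\end{enumerate}
\end{prop}

\begin{proof}
Take a family of bordisms in $Y\times[0,\infty)$. Add a real parameter $\nu$ to the $\R$-components of its three paths, and count $\nu$ among the parameters $u$. Then \eqref{eq:R} is defined for $\nu>0$. We show that it extends smoothly across $\nu=0$. Uniqueness and the axioms follow by continuity, and pulling back along $y\mapsto y^2$ gives the concordance.

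\emph{Step 1: a splitting near a zero of $\sigma$.} Suppose $\sigma$ vanishes at $(u_0,t_0)$, where $\nu=0$. Let $N$ be the box of radius $\epsilon$ about this point, with coordinates $(u,t,\theta)$. Since $\partial_\nu\sigma\ne0$, we can use $\sigma$ as a coordinate on $N$. Let $\chi=\chi_0((t-t_0)/\epsilon)$, where the bump function $\chi_0$ is supported in $(-1,1)$ and equals $1$ on $[-\frac23,\frac23]$. The flow $\varphi$ of $\cD=\chi\sigma D$ preserves $N$. For $n\in N$ put $\gamma^n(\xi)=\gamma(\varphi_\xi n)$. For $\zeta$ of length greater than $2$ put
\[
T(n,\zeta)=E\big((\gamma^{\varphi_\zeta n},1);\gamma^n,\zeta;(\gamma^n,1)\big).
\]
This is a cocycle over $\varphi$. We check the hypotheses of Lemma~\ref{lem:split}.

With $F=\chi\sigma$ we have $\cD^2=F^2\partial_t+F(DF)D$. The first derivatives of its coefficients are $O(|F|)$ on the reduced manifold, where the odd function $DF$ vanishes. Along a reduced orbit $\dot t=F^2$, so $\int_0^\tau|F|\le(2\epsilon\tau)^{1/2}$. Gronwall's inequality, applied to the successive variational equations, bounds each derivative of $\varphi_\tau$ by $Ce^{C\sqrt{|\tau|}}$.

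At the point $p\in W$ lying under $(u_0,t_0)$, the operator $e_t$ is the identity on $B$ and has spectral radius less than $1$ on the spectral complement. Choose an integer $m\ge3$ for which $e_m$ has norm at most $\frac14$ on the complement. In the coordinates $u=u_0+\epsilon u'$ and $t=t_0+\epsilon t'$, reduced orbits solve $\dot t'=\epsilon\chi_0^2(\sigma/\epsilon)^2$, and $\sigma/\epsilon$ is smooth up to $\epsilon=0$. So the reduced paths $\gamma^n$ form a smooth family in $(\epsilon,u',t')$, constant at $p$ when $\epsilon=0$. Hence $T(n,m)\to e_m$ uniformly as $\epsilon\to0$.

Fix a small $\epsilon$. Lemma~\ref{lem:split} gives a smooth splitting $\cH=L\oplus K$ over $N$, invariant under $T(-,m)$, with $L$ of finite rank. It is invariant under every $T(-,\zeta)$. Indeed, $m$ is central, so an off-diagonal block of $T(-,\zeta)$ intertwines the iterates of $T(-,m)$ on $L$ and on $K$. The estimates of the lemma force such a block to vanish with all derivatives. They also show that all derivatives of $T(n,\eta)P_K$ in $(n,\eta)$ are $O(e^{-c\tau})$ in trace norm, for some $c>0$.

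On $L$ the cocycle is invertible, so it extends to an action of $\E^{1|1}$. In a frame, this action is parallel transport for an operator $\cD+\Gamma$. On the subsupermanifold $\sigma=0$ the flow is trivial and the paths $\gamma^n$ are constant. There $L=B$ by uniqueness, and $T=1$ on $L$. Thus $\Gamma$ vanishes on $\sigma=0$, and $\Gamma=\sigma A$ with $A$ smooth.

\emph{Step 2: a piece containing a zero.} Consider a piece $[Z',Z]$ of the path, within $\epsilon/2$ of $t_0$, with any collars at its ends. Suppose $\sigma(u_0,-)$ has a zero on this closed interval. Its rescaled length then tends to infinity as $u\to u_0$. Cut off a piece of rescaled length $3$ at each end, using the collars $(\gamma^n,1)$. This is allowed because orbits move by $O(\epsilon^2)$ in bounded time, so $\chi=1$ wherever it matters. The two end propagators are smooth in $u$.

The remaining propagator is $T(n',\eta)$, where $n'=\varphi_3Z'$ and $\varphi_\eta n'=n''=\varphi_{-3}Z$. Its $L$-part is parallel transport for $D+A$ from $n'$ to $n''$, which is smooth for all $u$ near $u_0$. For its $K$-part, let $\mu(u)$ be the minimum of $|\sigma|$ between $n'$ and $n''$. Since $\sigma$ is Lipschitz and the interval has length bounded below, $\tau\ge c'/\mu$. By \eqref{eq:eta}, each derivative of $\eta$ is bounded by a power of $1/\mu$. So all derivatives of the $K$-part vanish faster than any power of $\mu$, and it extends smoothly by zero where $\mu=0$.

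\emph{Step 3: the general bordism.} By compactness, $[0,t]$ divides into finitely many pieces, each either as in Step 2 or free of zeros of $\sigma(u_0,-)$. If there are zeros, an end piece of the second kind can be lengthened toward the nearest zero until its rescaled length exceeds $2$. We cut along thin collars. Each factor is smooth, and the last factor is a propagator of $E$, which gives (E3). This proves (a).

\emph{Step 4: the limit.} On constant paths, the first claim of (b) follows by letting $y\to0$. Now let $\gamma$ lie in the interior of $\{f=1\}$, at $y=0$, so that $\sigma=\tanh\nu$. At $\nu=0$ the $K$-part vanishes, and the end pieces contribute $\iota_{r_1}$ and $\pi_{r_0}$. It remains to compute $A$ at $\nu=0$.

Let $e$ be a local frame of $B$, and let $e^*$ be the dual frame composed with $P$. Use the frame $P_Le$ of $L$. Both $P_Ke$ and $e^*|_K$ are $O(\nu)$, and $\cD\Gamma+\Gamma^2=O(\nu^2)$. Therefore
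\[
e^*(\gamma(\varphi_\zeta n))\,T(n,\zeta)\,e(\gamma(n))=1-\theta\nu A(n)+O(\nu^2).
\]
Let $x$ and $v$ be the $Y$-components of $\gamma$ and $D\gamma$ at $n$. Modulo $\nu^2$, and in a chart, $\gamma^n$ is the path $(t',\theta')\mapsto(x+\theta'\nu v,\nu)$. By smoothness, the first order term on the left is the sum of a derivative in the $\R$-direction and a term linear in $v$. The former is $-\theta\nu q(x)$. So $A=q(x)+\omega_x(D\gamma)$ for a matrix $\omega$ of $1$-forms, which is the local form of a connection. This proves (b).

In case (c), $\cD+\Gamma$ is the restriction of $\sigma\nabla^U_D+Q_U$ to $L$. Apply this operator to $P_Le$ and pair with $e^*$. Since $P$ commutes with $Q_U$, we get $\Gamma=\sigma(e^*\nabla^U_De+q)+O(\nu^2)$.
\end{proof}

Taking $f=1$ and $B=0$ gives the following.

\begin{cor}\label{cor:gapped}
A theory all of whose eigenvalues have positive real part is concordant to zero.
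\end{cor}

\section{Feedback with a dead time}

The hypothesis of Proposition~\ref{prop:adiabatic} fails wherever the kernel of $Q$ jumps. In this section we deform an arbitrary theory so that it holds.

\subsection{Inserting the supercharge}

Let $\cA$ be a graded Hilbert space with trivial $G$-action. Suppose it carries a super semigroup $\cA(\zeta)=e^{-tQ_\cA^2}(1-\theta Q_\cA)$, smooth and trace class for $t>0$, with $\cA(t)$ strongly continuous at $t=0$. Let $C$ be an invariant smooth map from $Y$ to the even part of $L^1(\cA)$. We say that $C$ has \emph{dead time} $6\delta$ if
\begin{equation}\label{eq:dead}
C(y)\,\cA(\zeta)\,C(y')=0\qquad\text{for all }y,y'\text{ and }0<t\le6\delta .
\end{equation}
Put $C_\delta=\cA(\delta)C\cA(\delta)$. By an \emph{exponential solution} of an equation on $\R^{1|1}$ we mean a solution that is an exponential polynomial in $t$.

\begin{prop}\label{prop:feedback}
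For every theory $E$ over $Y$ there is a theory $E^C$ on $\cH\otimes\cA$, concordant to $E\otimes\cA$, with the following property. At each $y$, evaluation at $0$ identifies the exponential solutions of
\begin{equation}\label{eq:closed}
(D+Q+Q_\cA+Q\otimes C_\delta)\psi=0
\end{equation}
that have values in $\cB_y\otimes\cA$ with the space $\cB_y^C$ of $E^C$. The supercharge sends $\psi(0)$ to $-(D\psi)(0)$.
\end{prop}

\begin{proof}
Given a bordism, consider triples $(h_1,h,h_0)$ of even functions on $S\times\R^{1|1}$, supported in $|t|\le\delta$, with $h=h_0$ near $[-r_0,r_0]$ and $h_\zeta=h_1$ near $[-r_1,r_1]$. Formula \eqref{eq:R} makes sense for small $\epsilon$, locally in $S$, if we change time on the three paths by $(1+\epsilon h_1)^{-1}$, $(1+\epsilon h)^{-1}$ and $(1+\epsilon h_0)^{-1}$. Let $\dot E(h_1,h,h_0)$ be its derivative at $\epsilon=0$.

By naturality, $\dot E$ is $C^\infty(S)$-linear in the triple. It extends to odd triples by use of an odd parameter. It depends on $h$ only near $[0,t]$, and differentiating (E2) gives a Leibniz rule. Triples that agree on fixed neighborhoods form a nuclear Fr\'echet space. On it $\dot E$ preserves smooth curves, so it is bounded \cite[\S2]{KM} and hence continuous. It therefore extends to $L^1(\cA)$-valued triples, with values in $L^1(\cH\otimes\cA)$.

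Let $\chi(t)$ be supported in $|t|<\delta$ and equal to $1$ for $|t|\le\delta/2$. For any path $\gamma$ put
\[
h_\gamma(Z)=\chi\,\cA(\delta Z^{-1})\,C(\gamma(Z))\,\cA(\delta Z).
\]
Here $\delta Z$ is the product in $\E^{1|1}$. Where both cutoffs equal $1$, we have
\begin{equation}\label{eq:inter}
\cA(\zeta)\,h_\gamma(\xi\zeta)=h_{\gamma_\zeta}(\xi)\,\cA(\zeta).
\end{equation}
For widths at most $\delta/80$ and lengths at most $\delta/4$, define
\[
E^C(c_1;\gamma,\zeta;c_0)=E(c_1;\gamma,\zeta;c_0)\otimes\cA(\zeta)+\dot E\big(h_{\gamma_1}\cA(\zeta),\ \cA(\zeta)h_\gamma,\ \cA(\zeta)h_{\gamma_0}\big).
\]
The triple is allowed by \eqref{eq:inter}. In a composite of two such operators, the terms linear in $\dot E$ add up to the correct term, by the Leibniz rule and \eqref{eq:inter}. The quadratic term vanishes by \eqref{eq:dead}, since it contains two factors $C$ separated by a time less than $6\delta$. So (E2) holds. Axioms (E1) and (E3) are inherited from $E$. Extend $E^C$ by Lemma~\ref{lem:local}(a). Scaling $C$ to zero gives a concordance to $E\otimes\cA$.

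On a constant path a time change only alters $\eta$. So $\dot E$ is a combination of $\partial_tE$ and $\partial_\theta E$, whose coefficients are integrals of $h$. Consequently $e^C_3$ commutes with $e_s\otimes1$ and equals a bounded operator composed with $e_s\otimes1$, for a suitable $s>0$. Here $e_s$ is taken at width $\delta/80$. Thus $e_s\otimes1$ acts invertibly on each generalized eigenspace of $e_3^C$ with nonzero eigenvalue. These spaces are finite-dimensional, so they lie in $\cB_y\otimes\cA$.

On $\cB_y$, the time changed propagator solves $(D+(1+\epsilon h)Q)\psi=0$. Moreover $\cA(\zeta)h_\gamma(Z)=\cA(\zeta Z^{-1})C_\delta\cA(Z)$ for $Z$ between $0$ and $\zeta$. Hence, for short lengths, $E^C$ on $\cB_y\otimes\cA$ is the sum of the first two terms of the Duhamel series for \eqref{eq:closed}. The other terms vanish by \eqref{eq:dead}. So $E^C$ is the solution operator of \eqref{eq:closed} on $\cB_y\otimes\cA$. Its finite-dimensional invariant subspaces on which it is invertible are spanned by the initial values of exponential solutions.
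\end{proof}

\subsection{Transfer functions}

Put $\bD=D+Q$ and $w=\bD^2=\partial_t+H$. As $D$ and $Q$ anticommute, $\bD$ and $Q$ generate a Clifford algebra over $\C[w,\lambda]$:
\[
\bD^2=w,\qquad Q^2=\lambda,\qquad \bD Q+Q\bD=2\lambda,
\]
where $\lambda$ acts by $H$. Holomorphic functions of $(w,\lambda)$ with values in this algebra act on exponential polynomials with values in $\cB_y$. A mode $e^{zt}$ in the generalized $\lambda$-eigenspace has $w=z+\lambda$.

Write $\hat k(w)=\int k(t)e^{-tw}dt$. Choose a nonnegative function $p$ of Gevrey order $3/2$ with integral $1$, supported in $[8\delta,9\delta]$. Put $\mathsf P(w)=e^{2\delta w}\hat p(w)$. Fix an integer $n\ge1$. Call a function \emph{admissible} if it has the form $\mathsf P^{2n}\hat k$, with $k$ smooth and compactly supported in $(0,\infty)$.

\begin{lem}\label{lem:transfer}
Let $\alpha$ and $\beta$ be polynomials in $\lambda$ of degree less than $n$ with admissible coefficients, whose kernels $k$ depend smoothly and invariantly on $y\in Y$ and have supports in a fixed compact set. Put
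\[
\Phi=\bD+\beta Q+\lambda\alpha\bD .
\]
There are a theory $E^\flat=E^C$ concordant to $E$ and an even functional $e^*$ on $\cA$ such that $\psi\mapsto u=(1\otimes e^*)\psi$ is a bijection from the exponential solutions of \eqref{eq:closed} to the exponential solutions of $\Phi u=0$ in $\cB_y$.
\end{lem}

\begin{proof}
Let $\epsilon_j=0$ for odd $j$ and $\epsilon_j=1$ for even $j$. We can write
\[
\Phi=\bD+\sum_{j=1}^{2n}Q^j\,\mathsf P^{j-1}K_j\,\bD^{\epsilon_j},\qquad K_j=e^{2\delta w}\hat k_j,
\]
where each $k_j$ is the convolution of $p$ with a smooth function of compact support in $(0,\infty)$. Take the space $\cC$, operator $\Lambda$, vector $v$ and functionals $m_k$ of Lemma~\ref{lem:line}, with $\ell$ large. Let $\cA=\C\oplus\cC^{4n}$, with components $(u,\psi_1,\psi_1',\dots,\psi_{2n},\psi_{2n}')$, and let $e^*$ be the first component. Consider the system
\begin{gather*}
\bD u=-Qo_1,\qquad \bD\psi_j=\psi_j',\\
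\bD\psi_1'=-\Lambda\psi_1+vu,\qquad \bD\psi_j'=-\Lambda\psi_j+vQo_j\quad(j\ge2),\\
o_j=m_{k_j}(\bD^{\epsilon_j}\psi_1)+m_p(\psi_{j+1}),\qquad \psi_{2n+1}=0,
\end{gather*}
where $\bD\psi_1$ in the last line stands for $\psi_1'$. Grade $\cA$ so that $u$ and $\psi_1$ are even, $\psi_j$ has parity $j$ for $j\ge2$, and $\psi_j'$ has parity opposite to $\psi_j$. After absorbing Koszul signs in the matrix entries, the system reads $(\bD+Q_\cA+Q\otimes C)\psi=0$. Here $C=\sum v_jo_j$ is even and of finite rank, $v_j$ denotes the vector that multiplies $Qo_j$, and $o_j$ is regarded as a functional on $\cA$. The operator $Q_\cA$ collects the other terms.

On $\cC^{4n}$ we have $Q_\cA^2=\Lambda$, which is invertible. So $\cA$ is the sum of the trivial theory $\C$ and a theory whose propagators vanish for $t\ge\ell$. By Corollary~\ref{cor:gapped}, $E\otimes\cA$ is concordant to $E$. The functions $o_j\cA(\zeta)v_i$ are built from $p$, $k_j$ and their derivatives and integrals on $[0,t]$, so they vanish for $t\le6\delta$. Thus \eqref{eq:dead} holds, and Proposition~\ref{prop:feedback} gives $E^C$.

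On exponential polynomials, $w+\Lambda$ is invertible and $m_k(w+\Lambda)^{-1}v=\hat k(w)$. Solving for the $\psi_j$ in the system above gives
\begin{equation}\label{eq:rec}
o_j=\hat k_j(w)\bD^{\epsilon_j}u+\hat p(w)Qo_{j+1}.
\end{equation}
Equation \eqref{eq:closed} has $C_\delta$ in place of $C$. We claim that this multiplies the right side of \eqref{eq:rec} by $e^{2\delta w}$. Put $\mathbb D=\bD+Q_\cA$. Let $\psi$ solve \eqref{eq:closed}, and put $z_j=o_j\cA(\delta)\psi$. There is a unique exponential solution $\tilde\psi$ of $\mathbb D\tilde\psi=-\sum v_jQz_j$ with the same $u$, and $\psi=\cA(\delta)\tilde\psi$. Now
\[
e^{-2\delta w}\cA(2\delta)\tilde\psi-\tilde\psi=\int_0^{2\delta}e^{-tw}\cA(t)\,\mathbb D\sum v_iQz_i\,dt ,
\]
and each $o_j$ annihilates the right side because of the dead time. So $z_j=e^{2\delta w}o_j\tilde\psi$, which proves the claim:
\[
z_j=K_j\bD^{\epsilon_j}u+\mathsf PQz_{j+1},\qquad \bD u=-Qz_1 .
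\]
This recursion determines the $z_j$, and hence $\psi$, from $u$. The remaining equation is $\Phi u=0$. Each step is reversible.
\end{proof}

\subsection{Slowing down the low energy states}

Let $E$ be a theory over $M$. Choose numbers $0<c_1<\dots<c_k$ and invariant functions $f_i\colon M\to[0,1]$ supported in $O^{c_i}$, such that the interiors $M_i$ of the sets $\{f_i=1\}$ cover $M$. On $M\times\R^k$ define
\begin{equation}\label{eq:s}
\sigma_i=1-f_i(x)(1-\tanh y_i),\qquad s(\lambda)=\prod_{i\,:\,\re\lambda<c_i}\sigma_i\in[-1,1].
\end{equation}
Since $\sigma_i=1$ off the support of $f_i$, the function $s$ is locally constant in $\lambda$ near the spectrum, and it is smooth in $(x,y)$ there.

\begin{prop}\label{prop:freeze}
There is a theory $E^\flat$ over $M\times\R^k$, concordant to the pullback of $E$, with the following property. At each point, $\cB^\flat$ has a $Q^\flat$-invariant subspace $\cB'$ such that
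\begin{enumerate}
\item $1\otimes e^*$ maps $\cB'$ isomorphically onto $\cB^{\le c_k}$ and carries $Q^\flat$ to $s(H)Q$;
\item all eigenvalues on $\cB^\flat/\cB'$ have positive real part.
\end{enumerate}
\end{prop}

\begin{proof}
Cover $M$ by finitely many sets $O^{c'}$ with $c_k+1<c'<c_k+2$, and let $n\ge1$ bound the ranks of the bands $B^{c'}$. Choose $R$ so that their eigenvalues lie in $|\lambda|<R-2$. In Steps 1 and 2 we regard $s\in[-1,1]$ as an independent variable, and $\lambda$ ranges over the compact set $|\lambda|\le R-1$, $\re\lambda\le c_k$. We norm the Clifford algebra by giving $\bD$ and $Q\bD$ the weight $(1+|w|)^{1/2}$. This norm is submultiplicative up to a constant.

\emph{Step 1: an exact transfer function.} Let $\chi$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For $L>1$ put $x_r=w-(1-r^2)\lambda=(D+rQ)^2$ and
\[
\Xi=\int_s^1Q(D+rQ)\int_0^\infty\chi(t-L)e^{-tx_r}\,dt\,dr,\qquad \Phi_s=e^{\Xi}(D+sQ).
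\]
The elements $Q(D+rQ)$ commute with each other. The function $\Xi$ is entire, and is bounded on $\re w\ge-R$. So $e^\Xi$ has a bounded inverse there.

Let $\Xi_\infty$ be obtained by replacing the inner integral by $1/x_r$. Differentiating in $s$ shows that $e^{\Xi_\infty}(D+sQ)=\bD$ whenever all $x_r\ne0$. The two inner integrals differ by
\[
x_r^{-1}e^{-Lx_r}\int_0^1\chi'(t)e^{-tx_r}dt,
\]
and the last integral decreases rapidly on every right half plane. Hence
\[
\Phi_s=e^{\Xi-\Xi_\infty}\bD=\bD+\beta Q+\lambda\alpha\bD,
\]
where $\alpha$ and $\beta$ are entire in $(w,\lambda)$ and vanish for $s=1$. The functions $e^{Lw}\alpha$ and $e^{Lw}\beta$ decrease rapidly on every right half plane. Since $\re(1-r^2)\lambda\le c_k$, there is also a constant independent of $L$ with
\begin{equation}\label{eq:tail}
|\alpha|+|\beta|\le Ce^{-L(\re w-c_k)}\qquad\text{for }\re w\ge c_k+1 .
\end{equation}

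\emph{Step 2: making it admissible.} By the Paley--Wiener theorem, $\alpha$ and $\beta$ are Laplace transforms of smooth functions supported in $[L,\infty)$ whose derivatives decay faster than any exponential. Cut these off at a large time, and multiply the transforms by $\mathsf P^{2n}$. As $\delta\to0$, the function $\mathsf P$ tends to $1$ locally uniformly and stays bounded on $\re w\ge-R$. So we obtain admissible $\tilde\alpha,\tilde\beta$ that approximate $\alpha,\beta$ as well as we like, uniformly in $(s,\lambda)$, in the norm
\[
\|g\|=\sup_{\re w\ge-R}(1+|w|)^2\,|e^{Lw}g(w)|.
\]
Put $w_0=(1-s^2)\lambda$ and $F=\tilde\beta-\beta+(1-s)\lambda(\tilde\alpha-\alpha)$. Let $\Psi=\mathsf P^{2n}\hat k_*$, where $k_*$ is a fixed bump function in $[L,L+1]$, so narrow that $\hat k_*$ has no zero in $|w|\le R$. Subtract $F(w_0)\Psi(w)/\Psi(w_0)$ from $\tilde\beta$. This small correction arranges $F(w_0)=0$. Using $\bD=(D+sQ)+(1-s)Q$ and $w-w_0=(D+sQ)^2$, we get
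\begin{equation}\label{eq:factor}
\bD+\tilde\beta Q+\lambda\tilde\alpha\bD=\Big(e^\Xi+\lambda(\tilde\alpha-\alpha)+\frac{F(w)}{w-w_0}\,Q(D+sQ)\Big)(D+sQ).
\end{equation}
If the approximation is good enough, the first factor on the right is invertible for $\re w\ge1-R$. The functions $\tilde\alpha,\tilde\beta$ are holomorphic in $\lambda$, smooth in $s$, and zero for $s=1$. They satisfy \eqref{eq:tail} with $C+1$ in place of $C$.

\emph{Step 3: interpolation.} Substitute $s=s(\lambda)$ from \eqref{eq:s}. Then $\tilde\alpha$ and $\tilde\beta$ are holomorphic in $\lambda$ near the spectrum, and zero near eigenvalues with $\re\lambda\ge c_k$. Over $O^{c'}$, take their remainders modulo the characteristic polynomial of $H$ on $B^{c'}$. Patch these with an invariant partition of unity. We obtain polynomials $\alpha^\flat,\beta^\flat$ in $\lambda$ of degree less than $n$ that act on $\cB^{\le c_k+1}$ exactly as $\tilde\alpha,\tilde\beta$ do.

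The coefficients of the remainders are Cauchy integrals over contours that can be chosen locally on $M$, independently of $L$. So they are admissible and smooth in $(x,y)$, and by compactness
\[
|\alpha^\flat|+|\beta^\flat|\le C'(1+|\lambda|)^{n}e^{-L(\re w-c_k)}\qquad\text{for }\re w\ge c_k+1,
\]
with $C'$ independent of $L$. Apply Lemma~\ref{lem:transfer} to $\Phi=\bD+\beta^\flat Q+\lambda\alpha^\flat\bD$.

\emph{Step 4: the spectrum.} By \eqref{eq:factor}, the solutions of $(D+s(H)Q)u=0$ in $\cB^{\le c_k}$ solve $\Phi u=0$. They define $\cB'$ and give (1). A mode $e^{zt}$ corresponds to the eigenvalue $-z$ of $E^\flat$. For (2) we must therefore show that there are no further solutions with $\re w\ge\re\lambda$.

For $\re\lambda\le c_k$ this follows from the invertibility of the first factor in \eqref{eq:factor}. For $c_k<\re\lambda\le c_k+1$ we have $\Phi=\bD$, which is invertible as $w\ne0$. For $\re\lambda>c_k+1$, the estimate of Step 3 and \eqref{eq:growth} bound $|\lambda\alpha^\flat|$, $|\beta^\flat|$ and $|\lambda\beta^\flat|$ by $C''e^{-L}$. If $L$ was chosen large enough, then
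\[
\Phi^2=(1+\lambda\alpha^\flat)^2w+2\lambda\beta^\flat(1+\lambda\alpha^\flat)+\lambda(\beta^\flat)^2
\]
is nonzero, because $|w|>1$. So $\Phi$ is invertible. The order of the choices is $n$, then $L$, then the accuracy in Step 2, which fixes $\delta$.
\end{proof}

\section{Concordance classes and the equivariant Chern character}

\subsection{The classification}

\begin{proof}[Proof of Theorem~\ref{thm1}]
For a bundle $N$, the theory of $N\oplus\Pi N$ is concordant to zero: take $q$ to be an odd involution and apply Corollary~\ref{cor:gapped}. So \eqref{eq:map} is well defined. It respects sums and products, and the index is a left inverse. It remains to show that every theory $E$ over $M$ is concordant to the theory of a bundle.

\emph{Step 1: successive limits.} Take $c_i$, $f_i$ and $E^\flat$ as in Proposition~\ref{prop:freeze}, and write $B_i=B^{c_i}$ and $P_i=P^{c_i}$. Put $T_k=E^\flat$. We define theories $T_i$ over $M\times\R^i$ by descending induction:
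\[
T_{i-1}=(R_{\sigma_i}T_i)|_{y_i=0}.
\]
We claim that the spectral data of $T_i$ are as follows, where $y_j=0$ for $j>i$. A generalized eigenspace of $E$ with $\re\lambda\le c_k$ appears, through $1\otimes e^*$, with supercharge
\begin{equation}\label{eq:modes}
Q\cdot\prod_{j\le i,\ \re\lambda<c_j}\sigma_j\ \Big/\prod_{j>i,\ \re\lambda\ge c_j}\sigma_j,
\end{equation}
unless the denominator vanishes, in which case it is absent. All remaining eigenvalues have positive real part.

For $i=k$ this is Proposition~\ref{prop:freeze}. Assume it for $i$. Along $\sigma_i=0$, the supercharge \eqref{eq:modes} vanishes on $B_i$. On the spaces with $\re\lambda>c_i>0$ that are present, it is a nonzero real multiple of $Q$. So Proposition~\ref{prop:adiabatic} applies, with $B$ identified with $B_i$. It defines $T_{i-1}$ and gives the claim for $i-1$. It also shows that $T_0$ is concordant to $E^\flat|_{y=(1,\dots,1)}$, and hence to $E$.

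By Proposition~\ref{prop:adiabatic}(b), over $M_i\times\R^{i-1}$ we have
\begin{equation}\label{eq:core}
T_{i-1}=\iota^{(i)}\,\Par(B_i,q_i,\nabla_i)\,\pi^{(i)},\qquad q_i=Q\prod_{j<i,\ \re\lambda<c_j}\sigma_j,
\end{equation}
for an invariant connection $\nabla_i$. The maps $\iota^{(i)}$ and $\pi^{(i)}$ depend only on the endpoints and the widths, so they are unaffected by later time changes.

\emph{Step 2: compatibility.} Let $j<i$. Over $(M_i\cap M_j)\times\R^{j-1}$, the theory $T_{j-1}$ can be computed from \eqref{eq:core}. The Riesz projection used at stage $j$ is then $P_j$, so
\begin{equation}\label{eq:compat}
\iota^{(j)}=\iota^{(i)}|_{B_j},\qquad \pi^{(j)}=P_j\pi^{(i)},\qquad \nabla_j=P_j\nabla_iP_j .
\end{equation}
To check the last identity, restrict to the dense open set where each $f_m$ is either less than $1$ or locally equal to $1$. There each stage between $i$ and $j$ either divides the odd endomorphism by $\sigma_m$ or, by Proposition~\ref{prop:adiabatic}(c), compresses the connection to $B_m$. The identity holds on this set, and so everywhere by continuity.

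\emph{Step 3: a bundle with the same limit.} Take $(U,Q_U)$ from Lemma~\ref{lem:model} with $c=c_k$, and regard the $B_i$ as spectral subbundles of $U$. Choose an invariant open cover by sets $M_i'$ with closures in $M_i$. We construct an invariant connection $\nabla^U$ on $U$ over $M\times\R^k$ such that
\[
P_i\nabla^UP_i=\nabla_i\quad\text{over }M_i'\times\R^{i-1}\times\{0\}\quad\text{for all }i .
\]
Start with any invariant connection, and suppose this holds for the indices greater than $i$. By \eqref{eq:compat}, the $1$-form $\nabla_i-P_i\nabla^UP_i$ on $M_i\times\R^{i-1}$ vanishes over $M_i\cap M_m'$ for $m>i$. Pull it back to $M_i\times\R^k$ and multiply it by an invariant cutoff supported in $M_i$ and equal to $1$ on $M_i'$. Adding the result to $\nabla^U$ achieves the condition for $i$ and preserves the earlier ones.

Put $T_k'=\Par(U,s(Q_U^2)Q_U,\nabla^U)$. It has the spectral data \eqref{eq:modes}, so Step 1 produces theories $T_i'$, with $T_0'$ concordant to the theory of the bundle $U$. The density argument of Step 2 shows that the connection in \eqref{eq:core} for $T_{i-1}'$ is $P_i\nabla^UP_i$. Over $M_i'$ this is $\nabla_i$.

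Let $F_i$ be the result of applying the remaining stages $i-1,\dots,1$ to $\Par(B_i,q_i,\nabla_i)$. Over $M_i'$ we now have
\[
T_0=\iota^{(i)}F_i\,\pi^{(i)},\qquad T_0'=\iota'^{(i)}F_i\,\pi'^{(i)} .
\]
The propagators $\iota'^{(i)}F_i\pi^{(i)}$ and $\iota^{(i)}F_i\pi'^{(i)}$ form an isomorphism between these theories. Over $M_i'\cap M_j'$ with $j<i$, the theory $F_i$ is $F_j$ composed with $P_j$ and the inclusion of $B_j$. So by \eqref{eq:compat} and its analog for $T'$, the isomorphisms agree on intersections. By Lemma~\ref{lem:local}(b), $T_0\cong T_0'$ over $M$. Hence $E$ is concordant to the theory of $U$.
\end{proof}

\subsection{Partition functions}

A gauged super circle is given by a super path $\gamma$ in $M\times\mathfrak g$, an element $\zeta$ of positive length, and $g\in G(S)$ with $\gamma_\zeta=g\gamma$. The \emph{partition function} of a gauged theory is
\[
Z_E(\gamma,\zeta,g)={\rm sTr}\big(g^{-1}E((\gamma_\zeta,r);\gamma,\zeta;(\gamma,r))\big)
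\]
for small $r$. It is smooth by (E3). By (E2) and cyclicity of the supertrace, it is independent of $r$ and unchanged by isomorphisms. A concordance of theories gives a concordance of partition functions, so Theorem~\ref{thm1} has the following consequence.

\begin{cor}
The partition function of every gauged theory $E$ over $M$ is concordant, as a function on gauged super circles, to the supertrace of the equivariant super holonomy of a bundle representing $\ind\,E$.
\end{cor}

On constant equivariant super loops, this supertrace is the bouquet of Chern characters of $\ind\,E$ by \cite[Theorem 1.1]{BEH}, up to sign conventions.

\appendix

\section{Invariant splittings and a trace class delay line}

\begin{lem}\label{lem:split}
Let $N$ be a supermanifold with compact reduced manifold, possibly with corners. Let $\varphi$ be a diffeomorphism of $N$ such that each derivative of $\varphi^i$ is bounded by $e^{o(|i|)}$. Let $\cH=B\oplus K_0$ with $B$ finite-dimensional, and let $T$ be a smooth map from $N$ to the bounded operators on $\cH$. Suppose that, on the reduced manifold, $T$ is sufficiently close to $1\oplus d$ with $\|d\|\le\frac14$. Put $T_i(n)=T(\varphi^{i-1}n)\cdots T(n)$.

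Then there are unique smooth subbundles $L$ and $K$, graphs of operators of norm at most $\frac12$ over $B$ and $K_0$, with $T(n)L_n=L_{\varphi n}$ and $T(n)K_n\subset K_{\varphi n}$. All derivatives of $T_i|_K$ are $O(2^{-i})$, and all derivatives of $(T_i|_L)^{-1}$ are $O((3/2)^i)$. The required closeness does not depend on $N$ or $\varphi$.
\end{lem}

\begin{proof}
Write $T=\left(\begin{smallmatrix}a&b\\c&d'\end{smallmatrix}\right)$. The graphs of $g\colon B\to K_0$ and $g'\colon K_0\to B$ are invariant exactly when
\[
g\circ\varphi=(c+d'g)(a+bg)^{-1},\qquad g'=\big(a-(g'\circ\varphi)c\big)^{-1}\big((g'\circ\varphi)d'-b\big).
\]
On the reduced manifold, each equation is a fixed point equation for a contraction of the ball of radius $\frac12$, with constant at most $\frac13$. Consider the induced map on $j$-jets along the reduced manifold, including odd directions. It is affine over the map on $(j-1)$-jets, and the $i$th iterate of its linear part has norm at most $3^{-i}e^{o(i)}$. By the fiber contraction theorem \cite{HP}, applied to a suitable iterate, all jets converge uniformly under iteration. So the fixed points are smooth and unique.

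On the reduced manifold, $T|_K$ has norm at most $\frac13$ and $(T|_L)^{-1}$ has norm at most $\frac54$, in the graph coordinates. A derivative of order $j$ of a product of $i$ factors has $O(i^j)$ terms. Each has at most $j$ differentiated factors, bounded by $e^{o(i)}$. This gives the estimates.
\end{proof}

\begin{lem}\label{lem:line}
For $\ell>1$ there are a Hilbert space $\cC$, a strongly continuous semigroup $e^{-t\Lambda}$ on it, and a vector $v$ in the domain of every power of $\Lambda$, with the following properties.
\begin{enumerate}
\item The semigroup is smooth and trace class for $t>0$, and is zero for $t\ge\ell$.
\item For each function $k$ of Gevrey order $3/2$ supported in $(0,\ell-1)$, there is a bounded functional $m_k$ with $m_k(e^{-t\Lambda}v)=k(t)$ for $t\ge0$. It depends linearly and continuously on $k$ in each Gevrey norm.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\cC=L^2(0,\ell)$. The Laplace transform identifies it with $H^2/e^{-\ell z}H^2$, where $H^2$ is the Hardy space of the right half plane. Let $e^{-t\Lambda}$ be multiplication by $e^{-t(z+\sqrt z)}$, and let $v=e^{-\sqrt z}$. The integral kernel of $e^{-t\Lambda}$ is $\kappa_t(x-x'-t)$, where
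\[
\kappa_t(x)=\frac{t}{\sqrt{4\pi}}\,x^{-3/2}e^{-t^2/4x}\quad(x>0),\qquad \kappa_t(x)=0\quad(x\le0).
\]
It is smooth on $\{t>0\}\times[0,\ell]^2$ and vanishes for $t\ge\ell$, which gives (1).

Put $J(\zeta)=\int k(t)e^{t\zeta}dt$ for $\zeta\in\C$. Repeated integration by parts gives $|J(\zeta)|\le Ce^{(\ell-1)\re\zeta-c|\zeta|^{2/3}}$ for $\re\zeta\ge0$. Define
\[
m_k(F)=\frac1{2\pi i}\int_{\re z=1}F(z)\,e^{\sqrt z}\,J(z+\sqrt z)\Big(1+\frac1{2\sqrt z}\Big)dz .
\]
The factor multiplying $F$ is $O(e^{(\ell-1)\re z-c'|z|^{2/3}})$ for $\re z\ge1$. So $m_k$ is bounded on $H^2$, and moving the contour to the right shows that it vanishes on $e^{-\ell z}H^2$. For $F=e^{-t\Lambda}v$, substitute $\zeta=z+\sqrt z$. The integral becomes $\frac1{2\pi i}\int e^{-t\zeta}J(\zeta)d\zeta$, over a contour on which $\re\zeta=O(|\zeta|^{1/2})$. We may move it to the imaginary axis, and Fourier inversion gives $k(t)$.
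\end{proof}

\end{document}
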